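# Global regularity of wave maps. Small data in the critical Besov space $\dot B^{n/2}_{2,\infty}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that wave maps from $\mathbb R^{1+n}$, $n\ge2$, to a compact Riemannian manifold are globally smooth when the data are smooth and small in $\dot B^{n/2}_{2,\infty}\times\dot B^{n/2-1}_{2,\infty}$. Only the individual dyadic pieces of the data need be small, and the threshold does not depend on the critical Sobolev norm or on the energy. For the target $S^n$, the statement fails in every critical Besov space $\dot B^{n/p}_{p,q}$ with $p>2$. The proof uses no gauge transformation. It controls the energy flux of directional pieces of the solution, a quantity that is insensitive to rotation by low frequencies.

## 1. Introduction

Fix $n\ge2$ and a smooth compact Riemannian manifold $\mathcal M$ without boundary, isometrically embedded in $\mathbb R^N$. Implicit constants may depend on $n$ and $\mathcal M$. We raise indices with $\mathrm{diag}(-1,1,\dots,1)$, put $\Box=\partial^\alpha\partial_\alpha$, and write $\nabla$ and $\partial$ for the spatial and spacetime gradients.

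A *wave map* is an $\mathcal M$-valued solution of
$$\Box\phi=\mathcal N:=\mathcal S(\phi)(\partial^\alpha\phi,\partial_\alpha\phi).\tag{1.1}$$
Here $\mathcal S$ is the second fundamental form. We extend it to a smooth family of symmetric bilinear maps $\mathcal S(p):\mathbb R^N\times\mathbb R^N\to\mathbb R^N$, with values in $(T_p\mathcal M)^\perp$ when $p\in\mathcal M$. The data $\phi[0]=(\phi(0),\partial_t\phi(0))$ take values in $T\mathcal M$. They are *classical* if they are smooth and equal to some $(p_0,0)$ outside a compact set. We subtract $p_0$ when taking Sobolev norms, and we write
$$\|f\|_{\dot B^s_{p,q}}=\big\|\,2^{ks}\|P_kf\|_{L^p}\big\|_{\ell^q_k}.$$

The Cauchy problem is locally well-posed in $H^s\times H^{s-1}$ for $s>n/2$ [KM, KS1, KS2]. At the critical regularity, Tataru [Ta1, Ta2] proved global existence for data small in $\dot B^{n/2}_{2,1}$; see also [CH]. Tao replaced this space by $\dot H^{n/2}=\dot B^{n/2}_{2,2}$ for spheres, first for $n\ge5$ [T1] and then for $n\ge2$ [T2]. Other targets were treated in [KR, SS, NSU, Kr], and all compact targets in all dimensions $n\ge2$ in [Ta3].

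Less is known beyond square summability. For $n=2$, Sterbenz and Tataru [ST1, Corollary 1.7] proved global regularity for data of energy $E$ whose $\dot B^1_{2,\infty}\times\dot B^0_{2,\infty}$ norm is at most $\varepsilon(E)$. Their $\varepsilon(E)$ tends rapidly to zero as $E\to\infty$. They also proved regularity below the least energy of a nonconstant harmonic sphere [ST2]. For equivariant maps, Germain [G] obtained small data global existence in a space similar to $\dot B^{n/2}_{2,\infty}$, and Chiodaroli and Krieger [CK] constructed global solutions of infinite critical norm.

We remove the summability condition, with no symmetry and no bound on the energy. Put $\sigma=1/2$ if $n\ge3$, and $\sigma=1/10$ if $n=2$.

**Theorem 1.1.** *There is $\varepsilon=\varepsilon(n,\mathcal M)>0$ with the following property. Let $s>n/2$, and let $\phi[0]\in H^s\times H^{s-1}$ satisfy*
$$\|\partial\phi(0)\|_{\dot B^{n/2-1}_{2,\infty}}\le\varepsilon .$$
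*Then the solution of (1.1) exists in $H^s\times H^{s-1}$ for all time, and it is smooth if the data are classical. For all $t$ and $k$,*
$$2^{k(n/2-1)}\|P_k\partial\phi(t)\|_{L^2}\lesssim\sup_j2^{-\sigma|j-k|}2^{j(n/2-1)}\|P_j\partial\phi(0)\|_{L^2}.\tag{1.2}$$

By (1.2), the $\dot B^{r-1}_{2,q}$ norm of $\partial\phi(t)$ is bounded by a constant times its initial value whenever $|r-n/2|<\sigma$ and $1\le q\le\infty$. In particular, Theorem 1.1 contains the main theorem of [T1], including its Sobolev bounds.

The data may have arbitrarily large critical Sobolev norm. For example, let $f:\mathbb R^n\to\mathcal M$ be smooth, nonconstant, close to $p_0$ in $C^n$, and equal to $p_0$ off $\{1<|x|<2\}$. The maps $p_0+\sum_{k=1}^K(f(2^kx)-p_0)$, with zero velocity, are admissible for every $K$. The $L^n$ norms of their gradients tend to infinity with $K$.

No further improvement is possible among critical Besov spaces.

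**Theorem 1.2.** *Let $\mathcal M=S^n$ and $2<p\le\infty$. There are classical data with $\|\partial\phi(0)\|_{\dot B^{n/p-1}_{p,1}}$ arbitrarily small whose solution blows up in finite time.*

By the Besov embeddings, for the target $S^n$ and $1\le p,q\le\infty$, smallness in $\dot B^{n/p}_{p,q}\times\dot B^{n/p-1}_{p,q}$ therefore guarantees global regularity **if and only if $p\le2$**. We do not prove continuous dependence in the critical Besov norm, and we do not address scattering.

We now describe the argument informally. Up to perturbative terms, the piece $\phi_0=P_0\phi$ solves
$$\Box\phi_0=2\sum_{l\ll0}B_l^\alpha\partial_\alpha\phi_0,$$
where $B_l^\alpha$ is an antisymmetric matrix of frequency $\lesssim2^l$. Its strength is the size $c_l$ of $P_l\phi$. A direct iteration needs $\sum c_l$ to be small. The renormalization of [T1, T2] replaces $c_l$ by $c_l^2$. We know only that $c_l\le\varepsilon$, so neither sum is controlled.

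A slowly varying antisymmetric potential rotates a wave in $\mathbb R^N$, but it hardly changes the position or direction of the wave's energy. We therefore use two kinds of norms.

- *Modulation* norms detect the rotation. We allow them to lose a small power of the time scale.
- *Flux* norms measure the energy that crosses Lipschitz hypersurfaces transverse to the direction of motion. They lose a small power of the angular resolution, and nothing in time.

The power gains in the multilinear estimates absorb both losses. The fluxes also replace the null frame spaces of [Ta2], since they imply the bilinear $L^2$ estimates (Lemma 4.1).

Several ingredients come from earlier work. Frequency envelopes and the antisymmetric form of the equation are taken from [T1, Ta3, ST1], and the latter goes back to Hélein [H]. Almost conservation of energy and characteristic energy across a frequency gap is used in [ST1]. The modulation analysis follows the pattern of [KM, Ta2, T2], and the composition estimate adapts an idea of [Ta3]. The angular Whitney decomposition is that of [TVV]. Bilinear estimates were derived from conservation laws in [KRT, PV, IT, WZ]. The supremum over curves in Lemma 4.1 is analogous to the width function of [ACP].

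## 2. Littlewood-Paley projections and flux norms

Norms such as $\|\cdot\|_2$ and $L^qL^r=L^q_tL^r_x$, and unlabelled integrals, are over $\mathbb R^{1+n}$. The *spectrum* of a function is the support of its spacetime Fourier transform, in the variable $\zeta=(\tau,\xi)$. The *modulation* of $\zeta$ is $\big||\tau|-|\xi|\big|$. We write $x_\pm=\max(\pm x,0)$ and $\mathcal L=\partial_t+i|\nabla|$, and we fix
$$\gamma=1/100,\qquad\eta=\gamma/(100n).$$

Let $0\le\chi\le1$ be an even bump function equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The multipliers $P_{\le k}$, $P^t_{\le d}$, $\Pi_{\le d}$, $Q^\pm_{\le d}$ have symbols
$$\chi(2^{-k}|\xi|),\qquad\chi(2^{-d}\tau),\qquad\chi(2^{-d}|\zeta|),\qquad\chi(2^{-d}(\tau\pm|\xi|)).$$
Put $P_k=P_{\le k}-P_{\le k-1}$, $u_k=P_ku$, $u_{\le k}=P_{\le k}u$, and so on. Also put
$$Q_{>d}=(1-Q^+_{\le d})(1-Q^-_{\le d}),\qquad Q_{\le d}=1-Q_{>d},\qquad Q_d=Q_{>d-1}-Q_{>d}.$$
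All these operators are bounded on $L^qL^2$. If $G$ has spectrum in $|\zeta|\le2^{d-5}$, then
$$\|Q_{>d}(Gu)\|_2\le\|G\|_\infty\|Q_{>d-3}u\|_2.\tag{2.1}$$

A function *has frequency $2^k$* if its spectrum lies in $2^{k-10}\le|\xi|\le2^{k+10}$. Functions on wider annuli of bounded ratio are split into $O(1)$ such pieces without comment. For $u$ of frequency $2^k$ we set $u^\pm=Q^\pm_{\le k-20}u$, so that $u=u^++u^-+Q_{>k-20}u$.

For dyadic $\theta<1$, let $(\omega_\kappa)_{\kappa\in K_\theta}$ be a maximal $\theta$-separated subset of $S^{n-1}$. Let $(p_\kappa)$ be a smooth partition of unity at scale $\theta$, with $p_\kappa$ supported within $2\theta$ of $\omega_\kappa$. For $\theta=1$ we use the single function $1$. The multiplier $P_\kappa$ has symbol $p_\kappa(\xi/|\xi|)$. The multiplier $\tilde P_\kappa$ is similar, with symbol equal to $1$ within $5\theta$ of $\omega_\kappa$ and supported within $10\theta$. Put $L_\kappa=\partial_t+\omega_\kappa\cdot\nabla$.

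All our norms are translation invariant, so convolutions with integrable kernels are harmless. At a fixed frequency, this covers $P_\kappa$, $\tilde P_\kappa$, smooth spatial multipliers, and the maps $u\mapsto u^\pm$.

Fix an even function $\beta$ on $\mathbb R^{1+n}$ of integral $1$, with $\beta(z)\sim\langle z\rangle^{-10n}$ and spectrum in $|\zeta|\le2^{-100}$. One obtains it by convolving $\langle z\rangle^{-10n}$ with a nonnegative band-limited Schwartz function. Set
$$\beta_{\kappa,\rho}(t,x)=\theta\rho^{-n-1}\beta\big(\theta t/\rho,\ (x-t\omega_\kappa)/\rho\big).$$
The constant $D=D(n)\ge100$ will be fixed in Lemma 2.2.

**Definition 2.1.** Let $\kappa\in K_\theta$. A function $V:\mathbb R^{1+n}\to[0,1]$ is *$\kappa$-monotone* if $(\partial_t+\omega\cdot\nabla)V\ge0$, in distributions, for every $\omega\in\mathbb R^n$ with $|\omega-\omega_\kappa|\le D\theta$. Let $\mathcal W(\kappa,\rho)$ be the set of all $\beta_{\kappa,\rho}*V$ with $V$ $\kappa$-monotone. Define
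$$[u]_{\kappa,\rho}^2=\sup_{W\in\mathcal W(\kappa,\rho)}\int(L_\kappa W)|u|^2 .$$

For $W\in\mathcal W(\kappa,\rho)$ we have, with constants independent of $D$,
$$D\theta|\nabla W|\le L_\kappa W\lesssim\theta/\rho,\qquad L_\kappa W(t,x+y)\lesssim\langle y/\rho\rangle^{10n}L_\kappa W(t,x).\tag{2.2}$$
If $\rho'\gtrsim\rho$, then $\beta_{\kappa,\rho'}\lesssim\beta_{\kappa,\rho'}*\beta_{\kappa,\rho}$. Hence
$$[u]_{\kappa,\rho}\lesssim(\theta/\rho)^{1/2}\|u\|_2,\qquad[u]_{\kappa,\rho'}\lesssim[u]_{\kappa,\rho}.\tag{2.3}$$
The function $W'=\beta_{\kappa,\rho'}*W$ belongs to $\mathcal W(\kappa,\rho')$. For $z=(t,x)$, (2.2) gives $|z\cdot\partial W|\le(|t|+|x-t\omega_\kappa|/\theta)L_\kappa W$. The fundamental theorem of calculus and translation invariance therefore yield
$$\int|W-W'|\,|u|^2\lesssim(\rho'/\theta)[u]_{\kappa,\rho}^2.\tag{2.4}$$

**Lemma 2.2.** *Let $u$ have frequency $2^k$, with $\xi/|\xi|\in\operatorname{supp}p_\kappa$ on its spectrum. Let $W\in\mathcal W(\kappa,\rho)$ with $\rho\ge2^{-k}/\theta$. If $D$ is large enough, then*
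$$\Big|\frac d{dt}\int W|u|^2dx-\int(L_\kappa W)|u|^2dx-2\operatorname{Re}\int W\bar u\cdot\mathcal Lu\,dx\Big|\le\frac12\int(L_\kappa W)|u|^2dx.$$

*Proof.* On such functions $\mathcal L=L_\kappa+iH$, where the symbol of $H$ is $|\xi|-\omega_\kappa\cdot\xi$ times a real cutoff to the sector. This symbol has size $2^k\theta^2$, so its kernel $K$ obeys $\int|y|\langle2^k\theta y\rangle^{20n}|K(y)|dy\lesssim\theta$. Since $H$ is self-adjoint, the left side is at most
$$\iint|K(y)|\,|W(x)-W(x-y)|\,|u(x)|\,|u(x-y)|\,dx\,dy.$$
By (2.2) and Cauchy–Schwarz, this is at most $C(n)D^{-1}\int(L_\kappa W)|u|^2dx$. ∎

**Definition 2.3.** For $u$ of frequency $2^k$ and $\nu\in\{0,\eta\}$, put
$$\mathcal F_{\theta,\rho}(u)^2=\sum_{\kappa\in K_\theta}\Big([P_\kappa u^+]_{\kappa,\rho}^2+[P_\kappa\overline{u^-}]_{\kappa,\rho}^2\Big),\qquad M_k^\nu(u)=\sup_{d\in\mathbb Z}2^{d/2-\nu(k-d)_+}\|Q_{>d}u\|_2,$$
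$$\|u\|_{S_k^\nu}=\|u\|_{L^\infty L^2}+M_k^\nu(u)+\sup_\theta\theta^\gamma\mathcal F_{\theta,2^{-k}/\theta}(u).$$
We abbreviate $S_k=S_k^\eta$.

These norms scale like $L^\infty L^2$ and are invariant under complex conjugation. By (2.3), they change by a bounded factor when $k$ changes by $O(1)$.

**Lemma 2.4.** *Let $u$ have frequency $1$, and let $\rho\ge1/\theta$.*

*(a) We have $\mathcal F_{\theta,\rho}(u)\lesssim\|u\|_{L^\infty L^2}+\sum_{d\le0}2^{d/2}\|Q_du\|_2$. If $u\in L^2$, then $\|u\|_{S_0^0}\lesssim\sum_d2^{d/2}\|Q_du\|_2$.*

*(b) We have $\mathcal F_{\theta,1/\theta}(u)\lesssim\mathcal F_{\theta,\rho}(u)+(\rho/\theta)^\eta M_0^\eta(u)$.*

*(c) We have $\sum_\kappa[\tilde P_\kappa u^+]_{\kappa,\rho}^2\lesssim\theta^{-2\gamma}\|u\|_{S_0}^2$. If $G$ has spectrum in $|\zeta|\le2^{-30}\theta$, then $\mathcal F_{\theta,\rho}(Gu)\lesssim\theta^{-\gamma}\|G\|_\infty\|u\|_{S_0}$.*

*Proof.* By conjugation it is enough to treat $u^+$.

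(a) When the right side is finite, $u^+$ is the sum of a free wave and the pieces $Q_du^+$. Integrate Lemma 2.2 in time. For the free wave, this bounds each flux by the energy in the corresponding sector. For the other pieces it gives $[P_\kappa Q_du^+]_{\kappa,\rho}^2\lesssim2^d\|P_\kappa Q_du^+\|_2^2$. Now sum in $\kappa$. For the second assertion, also use Bernstein's inequality in $\tau$.

(b) Let $2^d\sim\theta/\rho$, and split $u^+=u'+u''$ with $u'=Q^+_{\le d}u^+$. Then
$$2^{-d/2}\|\mathcal Lu'\|_2+\sum_{d'}2^{d'/2}\|Q_{d'}u''\|_2\lesssim(\rho/\theta)^\eta M_0^\eta(u).$$
So (a) handles $u''$ at both scales $1/\theta$ and $\rho$. We may assume that the right side of (b) is finite. Then $[P_\kappa u']_{\kappa,1/\theta}$ is finite too, because $\beta_{\kappa,1/\theta}$ is bounded by a multiple of $\beta_{\kappa,\rho}$.

Apply Lemma 2.2 to $P_\kappa u'$, once with $W\in\mathcal W(\kappa,1/\theta)$ and once with $W'=\beta_{\kappa,\rho}*W$. Subtract and integrate in time. By (2.4), the boundary terms vanish along a sequence, and
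$$[P_\kappa u']_{\kappa,1/\theta}^2\lesssim[P_\kappa u']_{\kappa,\rho}^2+2^{-d/2}[P_\kappa u']_{\kappa,1/\theta}\|P_\kappa\mathcal Lu'\|_2 .$$
Absorb the last term and sum in $\kappa$.

(c) Expand $\tilde P_\kappa u^+$ using the $O(1)$ caps $\kappa'\in K_{\theta/2}$ that it meets. Every $\kappa$-monotone $V$ is $\kappa'$-monotone, with $L_\kappa V\le2L_{\kappa'}V$. Also $\beta_{\kappa,\rho}\sim\beta_{\kappa',2\rho}$. This proves the first claim. For the second, write
$$P_\kappa(Gu)^+=P_\kappa(G\tilde P_\kappa u^+)^++P_\kappa(GQ_{>-20}u)^+,$$
and use (2.3) on the last term. ∎

## 3. The main proposition

**Definition 3.1.** A *frequency envelope* is a sequence with $0<c_k\le\varepsilon$ and $c_k\le2^{\sigma|j-k|}c_j$ for all $j,k$. The data *lie under* $c$ if $\|P_k\partial\phi(0)\|_{L^2}\le c_k2^{k(1-n/2)}$ for all $k$.

Let $\phi$ be a smooth wave map on $I=[0,T]$ with classical data. We always extend $\phi$ as a free wave outside $I$, so that $\Box\phi=1_I\mathcal N$.

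**Proposition 3.2 (Main proposition).** *There are $C_0$ and $\varepsilon>0$, independent of $T$, such that if the data lie under a frequency envelope $c$, then*
$$\|\partial\phi_k\|_{S_k}\le C_0c_k2^{k(1-n/2)}\quad\text{for all }k.\tag{3.1}$$

To deduce Theorem 1.1, we use the local theory [KM, KS1, KS2] in the following form. For $s>n/2$, equation (1.1) is locally well-posed in $H^s\times H^{s-1}$. The existence time depends only on the norm, the dependence on the data is continuous, and higher regularity persists.

For nontrivial classical data, take $c_k$ to be the supremum in (1.2). Then (3.1) gives (1.2) throughout the lifespan. Fix $n/2<s'<\min(s,n/2+\sigma)$. The bound (1.2) controls $\|\partial\phi(t)\|_{\dot H^{s'-1}}$. Together with conservation of energy, it controls the $H^{s'}\times H^{s'-1}$ norm on bounded time intervals. Hence the solution is global and smooth.

General data are limits in $H^s\times H^{s-1}$ of classical data, obtained by mollifying, truncating and projecting. The preceding bounds are uniform along such a sequence. The theorem follows after halving $\varepsilon$.

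We prove Proposition 3.2 by continuity in $T$. By Lemma 2.4(a), free waves obey (3.1) with some constant, which settles $T=0$. Time cutoffs are bounded on $S_k$, by Proposition 5.1(a) below, whose proof is independent of this section. By Duhamel's formula, changing $T$ to $T'$ therefore changes $\partial\phi_k$ in $S_k$ by
$$\lesssim\|P_k\mathcal N\|_{L^1([T,T'];L^2)}\lesssim_\phi|T'-T|\min(2^{kn/2},2^{-kn}).$$
So the best constant in (3.1) is continuous in $T$. It remains to prove the next statement, and then to take $C_0$ large and $\varepsilon$ small.

**Proposition 3.3 (Reduced main proposition).** *Put $b_k=2C_0c_k2^{k(1-n/2)}$ and $\delta=2C_0\varepsilon\le1$. If the data lie under $c$ and*
$$\|\partial\phi_k\|_{S_k}\le b_k\quad\text{for all }k,\tag{3.2}$$
*then $\|\partial\phi_k\|_{S_k}\lesssim c_k2^{k(1-n/2)}+\delta^{1/2}b_k$.*

From now on, implicit constants do not depend on $C_0$, $\varepsilon$ or $T$. We often use $2^{k(n/2-1)}b_k\le\delta$. By scaling, it suffices to prove the conclusion for $k=0$.

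Sections 4 and 5 contain the product estimates. Section 6 isolates the low-frequency potential, and Section 7 exploits its antisymmetry. Section 8 closes the argument, and Section 9 proves Theorem 1.2.

## 4. Products of two waves

Let $a$ and $b$ have frequencies $2^j$ and $2^k$, with $j\le k+O(1)$. Fix a sign for each. Write $a_\lambda$ for $P_\lambda a^+$ or $\overline{P_\lambda\overline{a^-}}$ according to the sign, and define $b_\kappa$ likewise. The spectrum of $a_\lambda$ lies near the null line through $(-1,\omega_\lambda)$. Put
$$\{a,b\}_\theta=\sum_{\kappa,\lambda\in K_\theta:\ |\omega_\kappa-\omega_\lambda|\le2D\theta}a_\lambda b_\kappa,\qquad\text{so that }\{a,b\}_1=a^\pm b^\pm .$$
Write $\kappa\sim\lambda$ if $2D\theta<|\omega_\kappa-\omega_\lambda|\le5D\theta$.

Insert the partitions of unity at both scales $\theta$ and $2\theta$. This shows that $\{a,b\}_{2\theta}-\{a,b\}_\theta$ is a sum, over $\kappa\sim\lambda$, of $O(1)$ products $a_\lambda b_\kappa$ in which each factor carries one further projection at scale $2\theta$. Those projections affect none of the estimates, and we suppress them.

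For $\rho\ge2^{-j}/\theta$, let $w_\rho(x)=\beta(0,x/\rho)$ and
$$E_{\lambda\kappa}(t)=\iint w_\rho(x-y)\,|a_\lambda(t,y)|^2\,|b_\kappa(t,x)|^2\,dx\,dy .$$

**Lemma 4.1.** *If $\|a\|_{S_j},\|b\|_{S_k}\le1$, then*
$$\Big\|\sum_{\kappa\sim\lambda}E_{\lambda\kappa}^{1/2}\Big\|_{L^2_t}\lesssim(\rho/\theta)^{1/2}\,\theta^{-2\gamma}\,(2^j\rho/\theta)^\eta .$$

*Proof.* By conjugation we may take both signs positive. Let $2^d\sim\theta/\rho$. We have
$$\|(1-Q^+_{\le d})a^+\|_2\lesssim(\rho/\theta)^{1/2}(2^j\rho/\theta)^\eta.$$
So this part of $a^+$ is acceptable, by Cauchy–Schwarz at each fixed time. By (2.3), the remaining parts $a'_\lambda=Q^+_{\le d}a_\lambda$ satisfy
$$\Big(\sum_\lambda[a'_\lambda]_{\lambda,\rho}^2\Big)^{1/2}\lesssim\theta^{-\gamma}(2^j\rho/\theta)^\eta.$$
With $e=w_\rho*_x|a'_\lambda|^2$, it therefore suffices to show that
$$\int e\,|b_\kappa|^2\lesssim(\rho/\theta)\,[a'_\lambda]_{\lambda,\rho}^2\,[b_\kappa]_{\kappa,\rho}^2\qquad(\kappa\sim\lambda).$$

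If $\xi_1,\xi_2$ lie in the sector $\lambda$, then $|\xi_1|-|\xi_2|=\omega_\lambda\cdot(\xi_1-\xi_2)+O(\theta|\xi_1-\xi_2|)$. Thus $e$ has spectrum in $|\xi|\lesssim1/\rho$, $|\tau+\omega_\lambda\cdot\xi|\lesssim\theta/\rho$. Using a reproducing kernel for this box, and $\beta_{\kappa,\rho}\sim\beta_{\lambda,\rho}$, we get
$$e\lesssim\rho^n\,\beta_{\kappa,\rho}*h,\qquad h:=\beta_{\lambda,\rho}*|a'_\lambda|^2 .$$

Call a Lipschitz curve $\Gamma:\mathbb R\to\mathbb R^n$ *admissible* if $|\dot\Gamma-\omega_\kappa|\le D\theta$. Let $\mathbf e$ be the unit vector in the direction of $\omega_\lambda-\omega_\kappa$. For admissible $\Gamma$, the indicator $V$ of $\{\mathbf e\cdot(x-\Gamma(t))>0\}$ is $\lambda$-monotone. Moreover, $L_\lambda V$ is at least $D\theta$ times the measure $dt\,d\mathcal H^{n-1}$ on the boundary of this set. Keep only the part of the boundary with $|x-\Gamma(t)|\le\rho$, and use the slow variation of $\beta$. This gives
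$$\theta\rho^{n-1}\int h(s,\Gamma(s))\,ds\lesssim\int(\beta_{\lambda,\rho}*L_\lambda V)|a'_\lambda|^2\le[a'_\lambda]_{\lambda,\rho}^2 .$$

Now define
$$U(t,x)=\sup\Big\{\int_{-\infty}^th(s,\Gamma(s))\,ds:\ \Gamma\text{ admissible},\ \Gamma(t)=x\Big\}.$$
We have just shown that $\sup U\lesssim\theta^{-1}\rho^{1-n}[a'_\lambda]_{\lambda,\rho}^2$. Prolonging curves by line segments shows that $U/\sup U$ is $\kappa$-monotone and that $L_\kappa U\ge h$. Hence
$$\int(\beta_{\kappa,\rho}*h)|b_\kappa|^2\le(\sup U)\,[b_\kappa]_{\kappa,\rho}^2,$$
which proves the claim. ∎

**Proposition 4.2.** *Let $j\le k+O(1)$, $\|a\|_{S_j}\le1$ and $\|b\|_{S_k^\nu}\le1$. Put $\mu=\min(j,m)$. Then for all $d$,*
$$\|Q_{>d}P_m(ab)\|_2\lesssim2^{\mu n/2+4(j-\mu)/5}\;2^{-d/2-(\mu-d)_+/5+\nu(m-d)_+}.\tag{4.1}$$

*Proof.* We may assume that $k-m=j-\mu+O(1)$, since otherwise $P_m(ab)=0$. At a fixed time, Bernstein's inequality gives
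$$\|P_m(ab)\|_{L^2_x}\lesssim2^{\mu n/2}\|a\|_{L^2_x}\|b\|_{L^2_x}.$$
If $d\ge j+C$ with $C$ large, then one factor must have modulation $\gtrsim2^d$, and (4.1) follows. So assume $d<j+C$. The same inequality bounds the contributions of $Q_{>j-20}a$ and $Q_{>k-20}b$ by $2^{\mu n/2-j/2}$, which is acceptable. It remains to treat $a^\pm b^\pm$.

For an angle $\theta$, take $\rho=\max(2^{-\mu},2^{-j}/\theta)$. If $|\omega_\kappa-\omega_\lambda|\le5D\theta$, then
$$\|P_m(a_\lambda b_\kappa)(t)\|_{L^2_x}^2\lesssim2^\mu\rho^{1-n}E_{\lambda\kappa}(t).\tag{4.2}$$
When $\mu=j$, this holds even without $P_m$, because $|a_\lambda|^2\lesssim2^{jn}\theta^{n-1}w_\rho*|a_\lambda|^2$. When $\mu<j$, the output frequency lies in $|\xi|\lesssim2^m$ and within $O(1/\rho)$ of the line $\mathbb R\omega_\kappa$. So $P_m$ may be replaced by convolution with a kernel $K$ satisfying $|K|*|K|\lesssim2^m\rho^{1-n}w_\rho$. Expand the square, and apply Cauchy–Schwarz to the pairs $a_\lambda(y)b_\kappa(x)$ and $a_\lambda(x)b_\kappa(y)$. This proves (4.2).

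Combining (4.2) with Lemma 4.1, and using $\rho\ge2^{-\mu}$, we obtain
$$\Big\|\sum_{\kappa\sim\lambda}\|P_m(a_\lambda b_\kappa)\|_{L^2_x}\Big\|_{L^2_t}\lesssim2^{\mu(n-1)/2+\eta(j-\mu)}\theta^{-1/2-3\gamma}.\tag{4.3}$$

Now let $\theta$ be a small dyadic constant times $2^{(d+\mu)/2-j}$, rounded to a power of two. Sum (4.3) over all angles $\ge\theta$. This bounds $P_m(a^\pm b^\pm-\{a,b\}_\theta)$ in $L^2$ by
$$2^{\mu n/2-d/2}\;2^{(0.53+\eta)(j-\mu)}\;2^{0.235(d-\mu)},$$
which is acceptable because $d<j+C$.

Consider $\{a,b\}_\theta$. Two null vectors of sizes $2^j$ and $2^k$, whose null lines make an angle $O(\theta)$, have Minkowski product $O(2^{j+k}\theta^2)$. If their sum has spatial frequency $2^m$, its modulation is therefore $O(2^{j+k-m}\theta^2)\ll2^d$. So again one factor must have modulation $\gtrsim2^d$.

Apply (4.2) to these parts, with $E_{\lambda\kappa}\lesssim\|a_\lambda\|_{L^2_x}^2\|b_\kappa\|_{L^2_x}^2$. Since $2^\mu\rho\gtrsim2^{(\mu-d)_+/2}$, we get the bound
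$$2^{\mu n/2}\,2^{-(\mu-d)_+/4}\,2^{-d/2}\big(2^{\eta(j-d)_+}+2^{\nu(k-d)_+}\big),$$
which is also acceptable. ∎

**Corollary 4.3.** *We have $\|u\|_{L^6L^\infty}\lesssim2^{k(n/2-1/6)}\|u\|_{S_k}$.*

*Proof.* Let $k=0$ and $\|u\|_{S_0}=1$. The part $Q_{>-20}u$ is bounded in $L^2L^\infty\cap L^\infty$. By Bernstein's inequality, $\{u,u\}_\theta=O(\theta^{n-1})$ in $L^\infty$.

Each product $u_\lambda u_\kappa$ with $\kappa\sim\lambda$ has spatial Fourier support of measure $O(\theta^{n-1})$. So (4.3), without $P_m$, bounds $\{u,u\}_{2\theta}-\{u,u\}_\theta$ in $L^2L^\infty$ by $\theta^{-3\gamma}$. By interpolation its $L^3L^\infty$ norm is $O(\theta^{1/3-2\gamma})$, which is summable. ∎

## 5. Multipliers and compositions

Define
$$\|g\|_{\mathcal A}=\|g\|_\infty+\sup_j2^{jn/2}\|g_j\|_{S_j}+\sup_d2^{d/2}\|P^t_{>d+5}\,g_{\le d}\|_{L^2L^\infty}.$$
A function of $t$ alone that has bounded variation belongs to $\mathcal A$. In particular, so does the indicator of any time interval, with a uniform bound. At frequency $2^m$ we also use the norm
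$$\|u\|_{Y_m}=\|u\|_{L^\infty L^2}+\sup_d2^{d/2+(m-d)_+/6}\|Q_{>d}u\|_2 .$$
By Lemma 2.4(a), $\|u\|_{S_m^0}\lesssim\|u\|_{Y_m}$. Put $\varkappa(i)=2^{i(n/2-4/5)}$ for $i\le0$, and $\varkappa(i)=2^{-i(n/2-1/5)}$ for $i\ge0$.

**Proposition 5.1.** *Let $\|v\|_{S_k^\nu}\le1$.*

*(a) If $l\le k-50$, then $\|g_{\le l}v\|_{S_k^\nu}\lesssim\|g\|_{\mathcal A}$.*

*(b) We have $\|P_m(g_{>k-50}v)\|_{Y_m}\lesssim\varkappa(m-k)\max_{|h-\max(k,m)|\le100}2^{hn/2}\|g_h\|_{S_h}$.*

*Proof.* In (b), a term $g_hv$ contributes only if $h=k+O(1)$ and $m\le k+O(1)$, or if $h=m+O(1)$ and $m>k$. Apply (4.1) and Bernstein's inequality in each case. In the second case $v$ is the low-frequency factor.

For (a), take $k=0$, replace $g$ by $g_{\le l}$, and normalize $\|g\|_{\mathcal A}=1$. For every $d$ we can write
$$g=G+r+\sum_{h>d-15}g_h,$$
where $G=P^t_{\le d-10}g_{\le d-15}$ is bounded and has spectrum in $|\zeta|\le2^{d-5}$, and $\|r\|_{L^2L^\infty}\lesssim2^{-d/2}$. By (4.1),
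$$\|Q_{>d'}(g_hv)\|_2\lesssim2^{-d'/2-(h-d')_+/5+\nu d'_-}\qquad\text{for all }d'.\tag{5.1}$$
Taking $d'=d$ and using (2.1) gives the modulation bound.

For the flux at angle $\theta$, take $2^d=2^{-30}\theta^2$. Lemma 2.4(c) handles $Gv$, and (2.3) handles $rv$. By (5.1) and Lemma 2.4(a), the term $g_hv$ contributes $O(2^{\eta|h|})$. These contributions sum to $O(\theta^{-2\eta})$, which is acceptable. ∎

In particular, $\|P_m(gv)\|_{S_m}\lesssim\varkappa(m-k)\|g\|_{\mathcal A}\|v\|_{S_k}$. Since $\sigma<\min(4/5,\,n-9/5)$, summation in $k$ gives
$$\|w_k\|_{S_k}\lesssim b_k\ \text{ for all }k\quad\Longrightarrow\quad\|P_m(gw)\|_{S_m}\lesssim\|g\|_{\mathcal A}\,b_m\ \text{ for all }m.\tag{5.2}$$

We now assume (3.2). The free extension of $\phi$ need not be uniformly bounded, so in coefficients we use instead
$$\psi=p_0+\sum_k\chi\big(2^k\operatorname{dist}(t,I)\big)\phi_k .$$
Then $\psi=\phi$ on $I$, and Proposition 5.1(a) gives $\|\partial\psi_k\|_{S_k}\lesssim b_k$.

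If $t-T\sim2^{-k}$, the bounds $\|\partial\phi_j\|_\infty\lesssim\delta2^j$ give $\psi(t)=\phi_{\le k}(T)+O(\delta)$. The same argument applies for $t<0$. So $\psi$ is bounded. Also, for $j\le d+1$,
$$\|P^t_{>d+5}\psi_j\|_{L^2L^\infty}\lesssim2^{jn/2-3d/2}b_j\le\delta\,2^{j-3d/2}.\tag{5.3}$$
It follows that $\|\psi\|_{\mathcal A}\lesssim1$.

**Proposition 5.2.** *If $F$ is smooth and $g=F(\psi)$, then $\|g\|_{\mathcal A}\lesssim_F1$ and $\|\partial g_k\|_{S_k}\lesssim_Fb_k$.*

*Proof.* Since $\partial g=F'(\psi)\partial\psi$, the second bound follows from (5.2) and the first bound for $F'$. We prove the first.

Let $\Phi=\psi_{<k}+s\psi_k$ with $0\le s\le1$. For $d\in\mathbb Z$, put $\Psi=\Pi_{\le d}\Phi$. Corollary 4.3 gives
$$\|\Phi-\Psi\|_{L^6L^\infty}+2^{-d}\|\partial\Psi\|_{L^6L^\infty}\lesssim2^{-d/6}.$$
We claim that
$$\|(1-\Pi_{\le d+5})F(\Psi)\|_{L^2L^\infty}\lesssim2^{-d/2}.\tag{5.4}$$
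To evaluate the left side at a point $z$, subtract the second-order Taylor polynomial of $F$ at $\Psi(z)$, composed with $\Psi$. This function is annihilated by $1-\Pi_{\le d+5}$. The remainder at $z'$ is $O(|\Psi(z')-\Psi(z)|^3)$, so its contribution is $\lesssim2^{-3d}\|\partial\Psi\|_{L^6L^\infty}^3$. This proves (5.4).

Taylor's formula, and (5.4) for $F$, $F'$ and $F''$, now give
$$F(\Phi)=\sum_{i=0}^2G_i\,(\Phi-\Psi)^{\otimes i}+R,\qquad\|R\|_{L^2L^\infty}\lesssim2^{-d/2}.$$
Here each $G_i$ is bounded and has spectrum in $|\zeta|\le2^{d+6}$.

Take $k=0$. Let $w$ have spatial frequency $O(1)$, with $\|w\|_*:=\sum_m\|w_m\|_{S_m}\lesssim1$. Since $\varkappa$ is summable and $\|\Phi-\Psi\|_{\mathcal A}\lesssim1$, we also have $\|(\Phi-\Psi)^{\otimes i}w\|_*\lesssim1$. By (2.1),
$$\|Q_{>d+11}(F(\Phi)w)\|_2\lesssim2^{-d/2+\eta d_-}\qquad\text{for every }d.$$
To bound the flux of $P_m(F(\Phi)w)$ at angle $\theta$, choose $2^d=2^{m-40}\theta^2$. Use Lemma 2.4(c) for the terms with $G_i$, and (2.3) for $Rw$. We conclude that
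$$\|P_m(F(\Phi)w)\|_{S_m}\lesssim2^{\eta m_-}\qquad\text{for all }m.$$

By the chain rule, $\Delta^n(F'(\Phi)\psi_0)$ is a finite sum of expressions $F_1(\Phi)w$ of the same kind. Hence $P_m(F'(\Phi)\psi_0)$ is $O(2^{-2nm})$ in $S_m$ for $m\ge0$. Integrating in $s$ and rescaling, we find
$$2^{mn/2}\big\|P_m\big(F(\psi_{\le k})-F(\psi_{<k})\big)\big\|_{S_m}\lesssim2^{-|m-k|/2}.\tag{5.5}$$
Summation in $k$ bounds the second term of $\|g\|_{\mathcal A}$.

For the third term, write $g$ as $F(\psi_{\le d-20})$ plus the differences in (5.5) with $k>d-20$. By Bernstein's inequality, the differences contribute
$$\lesssim2^{-d/2}\sum_{m\le d+1,\ k>d-20}2^{-|m-k|/2}\lesssim2^{-d/2}.$$
By (5.3), replacing $\psi_{\le d-20}$ by $\Pi_{\le d-10}\psi_{\le d-20}$ costs $O(2^{-d/2})$ in $L^2L^\infty$. Then (5.4) finishes the proof. ∎

## 6. Linearization

For scalar functions, put $\mathcal T(a,b,c)=\int\partial^\alpha a\,\partial_\alpha b\;c$. The test functions $c$ and $v$ in this section belong to $L^1L^2\cap L^2$. This is ensured in our applications by time cutoffs, and it justifies the integrations by parts.

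**Lemma 6.1.** *Let $a,b,c$ have frequencies $2^j,2^k,2^m$, with $j\le k+O(1)$ and $\|\partial a\|_{S_j},\|\partial b\|_{S_k}\le1$.*

*(i) If $m=k+O(1)$, then $|\mathcal T|\lesssim2^{j(n/2-1)}2^{(\eta+\nu)(k-j)}\|c\|_{S_m^\nu}$.*

*(ii) If $m=k+O(1)$, then $|\mathcal T|\lesssim2^{j(n/2-1)}2^{\eta(k-j)}\sup_{d\le j+20}2^{d/2+(j-d)/6}\|Q_{>d}c\|_2$.*

*(iii) If $j=k+O(1)$ and $m\le k+O(1)$, then $|\mathcal T|\lesssim2^{m(n/2-1)}2^{-(k-m)/5}\|c\|_{S_m}$.*

*(iv) If $j\le O(1)$, $a$ has spectrum in $|\tau|\lesssim1$, and $f,c\in S_0$, then*
$$\Big|\int(\Box a)\,f\,c\Big|\lesssim2^{j(n/2-1)+j/6}\|f\|_{S_0}\|c\|_{S_0}.$$

*Proof.* We begin with (iv). We have $\|Q_d\Box a\|_2\lesssim2^{d/2+\eta(j-d)_+}$, and only $d\le O(1)$ occurs. Pair each such piece with $fc$ using (4.1). The total is
$$\lesssim2^{j(n/2-4/5)}\sum_{d\le O(1)}2^{-(j-d)_+/6}\lesssim(1+|j|)\,2^{j(n/2-4/5)},$$
which suffices.

For the other parts take $k=0$. In (i) and (iii), normalize $c$ and split each factor at time frequency $2^C$, with $C$ large. If one factor has time frequency above $2^C$, then another has time frequency $\gtrsim2^C$. Place these two in $L^2$ and the third in $L^\infty L^2$. Bernstein's inequality then gives the acceptable bound $2^{\min(j,m)n/2}$.

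We may thus assume that all three factors have spectrum in $|\tau|\lesssim1$. We use the identity
$$2\mathcal T=\int\big(ab\,\Box c-ac\,\Box b-bc\,\Box a\big),$$
and decompose each pairing by modulation.

In (i), the last term is covered by (iv). Since $\|a\|_{S_j}\lesssim2^{-j}$, (4.1) bounds each of the first two terms by
$$2^{j(n/2-1)}\sum_{d\le O(1)}2^{-(j-d)_+/5+(\eta+\nu)d_-}\lesssim2^{j(n/2-1)}2^{(\eta+\nu)|j|}.$$

In (iii), the same computation, with $c$ as the low-frequency factor, bounds the last two terms by $2^{mn/2+2\eta|m|}$. For the first term, use $\|Q_d\Box c\|_2\lesssim2^{\max(d,m)}2^{d/2+\eta(m-d)_+}$. By (4.1), that term is
$$\lesssim2^{m(n/2-4/5)}\sum_{d\le O(1)}2^{\max(d,m)-(m-d)_+/6}\lesssim2^{m(n/2-4/5)}.$$

In (ii), normalize the supremum to $1$. Lemma 2.4(a) gives $\|Q_{\le j+20}c\|_{S_0^0}\lesssim1$, so (i) applies to this part of $c$. The other part satisfies $\|Q_{>j+20}c\|_2\lesssim2^{-j/2}$, and
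$$\mathcal T(a^++a^-,\,Q_{\le j}b,\,Q_{>j+20}c)=0.$$
The remaining products of $\partial a$ and $\partial b$ are bounded in $L^2$ by
$$\|Q_{>j-20}\partial a\|_{L^2L^\infty}\|\partial b\|_{L^\infty L^2}+\|\partial(a^++a^-)\|_\infty\|Q_{>j}\partial b\|_2\lesssim2^{j(n-1)/2+\eta|j|}.$$
This proves (ii). ∎

If $j\le k-30$, then (ii) and duality give $\|\partial^\alpha a\,\partial_\alpha b\|_2\lesssim2^{j(n-1)/2+\eta(k-j)}$. Summing in $j$, we get for $l\le-50$ and $b$ of frequency $1$
$$\|\partial^\alpha\psi_{\le l}\otimes\partial_\alpha b\|_2\lesssim\delta\,2^{l(1/2-\eta)}\|\partial b\|_{S_0}.\tag{6.1}$$

We now bring in the geometry. Define the antisymmetric matrix
$$\Omega(p)[X]=\mathcal S(p)(X,\cdot)-\mathcal S(p)(X,\cdot)^{\mathsf T}.$$
If $p\in\mathcal M$ and $Y\in T_p\mathcal M$, then $\Omega(p)[X]Y=\mathcal S(p)(X,Y)$, because $\mathcal S(p)$ is normal-valued. Put $\psi_{\rm lo}=\psi_{\le-50}$ and $\psi_{\rm hi}=\psi-\psi_{\rm lo}$. By the symmetry of $\mathcal S$, on $I$ we have
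$$\mathcal N=\mathcal S(\psi)(\partial^\alpha\psi_{\rm hi},\partial_\alpha\psi_{\rm hi})-\mathcal S(\psi)(\partial^\alpha\psi_{\rm lo},\partial_\alpha\psi_{\rm lo})+2\Omega(\psi)[\partial^\alpha\psi_{\rm lo}]\partial_\alpha\psi.\tag{6.2}$$
With $g=\Omega(\psi)$, define
$$B^\alpha_{\le l}=g_{\le l}[\partial^\alpha\psi_{\le l}],\qquad B_l^\alpha=B^\alpha_{\le l}-B^\alpha_{\le l-1}=g_{\le l}[\partial^\alpha\psi_l]+g_l[\partial^\alpha\psi_{<l}].$$
These matrices are real and antisymmetric, and $\|B_{\le l}\|_\infty\lesssim\delta2^l$.

**Lemma 6.2.** *If $l\le-50$ and $b,v$ have frequency $1$, then*
$$\Big|\int v\cdot B_l^\alpha\partial_\alpha b\Big|\lesssim\delta\,2^{(\eta+\nu)|l|}\,\|\partial b\|_{S_0}\|v\|_{S_0^\nu}.$$
*This remains true if $g$ and $\psi$ are convolved with bounded measures.*

*Proof.* For $g_{\le l}[\partial^\alpha\psi_l]$, use Proposition 5.1(a) and Lemma 6.1(i). For $g_l[\partial^\alpha\psi_j]$ with $j<l$, use (5.1) and Lemma 6.1(ii). They give the factor $\delta\,2^{-(l-j)/5}2^{(\eta+\nu)|j|}$, which we sum in $j$. ∎

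Let $\tilde\phi=\sum_{|k|\le5}\phi_k$.

**Proposition 6.3.** *On $I$ we have $P_0\mathcal N=2P_0(B^\alpha_{\le-50}\partial_\alpha\tilde\phi)+\mathcal E$, where*
$$\Big|\int v\cdot\mathcal E\Big|\lesssim\delta\,b_0\|v\|_{S_0}$$
*for every $v$ of frequency $1$ supported in $I\times\mathbb R^n$.*

*Proof.* Replace $v$ by $P_0v$, and normalize $\|v\|_{S_0}=1$. By (6.2), we must sum terms $\mathcal T(\psi_j,\psi_k,fv)$ with $j\le k$. Here $f$ comes from a finite list of smooth functions of $\psi$, so Proposition 5.2 applies to it. When $j\le-50<k$, the coefficient is $2\Omega(\psi)$.

First consider $c_{(m)}=P_m(f_{>-50}v)$. Either $k=m+O(1)$, or $k>m$ and $j=k+O(1)$. Parts (ii) and (iii) of Lemma 6.1 bound the two sums by $\|c_{(m)}\|_{Y_m}$ times, respectively,
$$b_m\sum_{j\le m+O(1)}\delta\,2^{-(m-j)/7}\qquad\text{and}\qquad\sum_{k>m}2^{m(n/2-1)-(k-m)/5}b_k^2.$$
Both quantities are $O(\delta b_m)$, since $\sigma<n-9/5$. By Propositions 5.1(b) and 5.2, $\|c_{(m)}\|_{Y_m}$ is $O(\varkappa(m)b_0)$ for $m\le0$, and $O(\varkappa(m)\delta)$ for $m\ge0$. So the sum over $m$ is
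$$\lesssim\delta^2b_0\Big(\sum_{m\le0}2^{m/5}+\sum_{m\ge0}2^{-m(n-6/5-\sigma)}\Big)\lesssim\delta^2b_0.$$

Next, $f_{\le-50}v$ is bounded in $S_0$ by Proposition 5.1(a). Terms with $k<-5$ vanish. Terms with $k>5$ have $j=k+O(1)$, and they sum to $O(\delta b_0)$ by Lemma 6.1(iii). The finitely many terms with $|k|\le5$ and $j>-50$ are $O(\delta b_0)$ by Lemma 6.1(i). What remains is exactly the term involving $B_{\le-50}$. ∎

## 7. The antisymmetry of the connection

We first estimate the test functions that arise from Lemma 2.2.

**Lemma 7.1.** *Let $u$ have spectrum in $1/2\le|\xi|\le2$, with $\|u\|_{S_0}+\|u-u^+\|_2\le1$. For each $\kappa\in K_\theta$, let $W_\kappa\in\mathcal W(\kappa,1/\theta)$ and $T_\kappa\in\{P_\kappa,1,0\}$. Then*
$$v=\sum_\kappa T_\kappa(W_\kappa P_\kappa u)\qquad\text{satisfies}\qquad\|v\|_{S_0}\lesssim\theta^{-\gamma-2\eta}.$$

*Proof.* Multiplication by $W_\kappa$ moves $\xi$ by at most $2^{-100}\theta$, so the summands are almost orthogonal in $L^2_x$. This gives the $L^\infty L^2$ bound. Together with (2.1) and (2.3), it also handles the contribution of $u-u^+$. We therefore replace $u$ by $u^+$ in the definition of $v$.

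For $\rho\ge1/\theta$, let $v_\rho$ be formed with $\beta_{\kappa,\rho}*W_\kappa$ in place of $W_\kappa$. By (2.4),
$$\|v-v_\rho\|_2\lesssim(\rho/\theta)^{1/2}\theta^{-\gamma}.\tag{7.1}$$
On the sector $\kappa$, multiplication by an element of $\mathcal W(\kappa,\rho)$ changes $\tau+|\xi|$ by at most $2^{-90}\theta/\rho$. If $2^d\le\theta^2$, take $\rho=\theta2^{-d}$. Then $Q_{>d}v_\rho$ depends only on $Q_{>d-3}u^+$. If $2^d>\theta^2$, the same is true of $Q_{>d}v$. Hence $M_0^\eta(v)\lesssim\theta^{-\gamma}$.

Next consider the flux at an angle $\theta'\le\theta$, and take $\rho=1/\theta'$. By (2.3) and (7.1), $v-v_\rho$ contributes $O(\theta^{-\gamma})$. For $\kappa'\in K_{\theta'}$, the function $P_{\kappa'}v_\rho$ is a sum of $O(1)$ terms. Each is obtained from $\tilde P_{\kappa'}u^+$ by multiplication by a bounded function and convolution with bounded measures. So Lemma 2.4(c) bounds the flux of $v_\rho$ by $O(\theta'^{-\gamma})$.

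Finally, let $\theta'>\theta$, and let $m=L_{\kappa'}W'$ with $W'\in\mathcal W(\kappa',1/\theta)$. At each time, local orthogonality gives
$$\int m|P_{\kappa'}v|^2dx\lesssim\sum_\kappa\int m|P_\kappa\tilde P_{\kappa'}u^+|^2dx\lesssim\int m|\tilde P_{\kappa'}u^+|^2dx .$$
To verify these two inequalities, note from (2.2) that $m$ is comparable to a superposition of the weights $\langle\theta(x-x_0)\rangle^{-20n}$. The norm dual to such a weighted $L^2$ norm is a Sobolev norm in $\xi$ at scale $\theta$. In that norm, the required square-sum bounds follow from the Leibniz rule and the finite overlap of the symbols.

Thus $\mathcal F_{\theta',1/\theta}(v)\lesssim\theta'^{-\gamma}$ by Lemma 2.4(c). Lemma 2.4(b) now gives $\mathcal F_{\theta',1/\theta'}(v)\lesssim\theta'^{-\gamma}+\theta^{-2\eta-\gamma}$. ∎

From now on, let
$$u=(\partial_t-i|\nabla|)\phi_0 .$$
By (3.2), $\|u\|_{S_0}+\|\mathcal L\phi_0^+\|_2\lesssim b_0$. Since $u^-=\overline{\mathcal L\phi_0^+}$ and $u^+=-2i|\nabla|\phi_0^++\mathcal L\phi_0^+$, we have
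$$\|u-u^+\|_2+\big\|u+2i|\nabla|\phi_0^+\big\|_2\lesssim b_0.\tag{7.2}$$

**Proposition 7.2.** *Let $\kappa\in K_\theta$, $W\in\mathcal W(\kappa,1/\theta)$ and $l\le-50$. For every interval $J\subset I$,*
$$\Big|\operatorname{Re}\int1_JW\,\overline{P_\kappa u}\cdot P_\kappa P_0(B^\alpha_{\le l}\partial_\alpha\tilde\phi)\Big|\lesssim\delta\,b_0^2\,\theta^{-2}\,2^{l/6}.$$

*Proof.* Call a quantity *negligible* if it obeys this bound. Put $\varphi=P_\kappa\phi_0$ and $w=\varphi^+$. By Lemma 7.1, the functions $WP_\kappa u$, $Ww$ and $W|\nabla|w$ are $O(\theta^{-2\gamma}b_0)$ in $S_0$. By Proposition 5.1(a), this remains true after multiplication by time cutoffs.

*Step 1: commuting the projection.* The kernel of $P_\kappa P_0$ has first moment $O(1/\theta)$. The difference $B_{l'}(t,x-y)-B_{l'}(t,x)$ is the convolution of $B_{l'}$ with a measure of mass $O(2^{l'}|y|)$. By Lemma 6.2 and translation invariance, the commutator of $P_\kappa P_0$ with $B_{\le l}$ contributes
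$$\lesssim\delta b_0^2\,\theta^{-1-2\gamma}\sum_{l'\le l}2^{l'(1-2\eta)},$$
which is negligible. So we may replace the last factor by $B^\alpha_{\le l}\partial_\alpha\varphi$.

*Step 2: smoothing the test function.* By (6.1), $\|B^\alpha_{\le l}\partial_\alpha\varphi\|_2\lesssim\delta b_02^{l/3}$. So changing the other factor by $O(b_0)$ in $L^2$ has a negligible effect. Using (7.2), replace $P_\kappa u$ by $-2i|\nabla|w$. Also replace $1_JW$ by
$$Z=(P^t_{\le-30}1_J)\,W.$$
It remains to estimate $\operatorname{Im}\int Z\,\overline{|\nabla|w}\cdot B^\alpha_{\le l}\partial_\alpha\varphi$.

*Step 3: smoothing the potential.* Put
$$g^\flat=P^t_{\le-30}g_{\le l},\qquad\psi^\flat=P^t_{\le-30}\psi_{\le l},\qquad A^\alpha=g^\flat[\partial^\alpha\psi^\flat].$$
Since $\|g_{\le l}-g^\flat\|_{L^2L^\infty}\lesssim1$, the replacement of $g_{\le l}$ by $g^\flat$ is negligible by (6.1).

For $j\le l$, the function $\partial P^t_{>-30}\psi_j$ has $L^2$ norm $O(b_j)$ and modulation $\gtrsim1$. Pair it with the product of $\partial\varphi$ and $g^\flat Z\overline{|\nabla|w}$, using (4.1) with $d=-35$. The result is $O(b_j2^{j(n/2-4/5)}\theta^{-2\gamma}b_0^2)$, and its sum over $j\le l$ is negligible. So we may replace $B_{\le l}$ by $A$.

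*Step 4: removing the other half-wave.* The spectrum of $ZA$ lies in $|\zeta|\le2^{-26}$. Thus $w$ and $\varphi-w$ interact only through their parts with $2^{-21}\le|\tau+|\xi||\le2^{-18}$. Those parts are $O(b_0)$ in $L^2$, and $\|A\|_\infty\lesssim\delta2^l$. So we may replace $\varphi$ by $w$.

*Step 5: the cancellation.* Let $\mathcal B=ZA^\alpha\partial_\alpha$ and $\langle f,h\rangle=\int\bar f\cdot h$. Since $ZA^\alpha$ is real and antisymmetric, $\mathcal B^*=\mathcal B+\partial_\alpha(ZA^\alpha)$. Therefore
$$2i\operatorname{Im}\langle|\nabla|w,\mathcal Bw\rangle=\big\langle w,[\,|\nabla|,ZA^\alpha]\partial_\alpha w\big\rangle-\big\langle w,\partial_\alpha(ZA^\alpha)\,|\nabla|w\big\rangle .$$
On these frequencies $|\nabla|$ is convolution with a Schwartz kernel. We write the commutator in terms of differences, as in Step 1.

Consider the terms in which a difference or a derivative falls on $Z$. We have $|\partial W|\lesssim\theta^{-1}L_\kappa W$, and the derivative of $P^t_{\le-30}1_J$ is bounded in $L^1_t$. So these terms are
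$$\lesssim\|A\|_\infty\big(\theta^{-1}[w]_{\kappa,1/\theta}^2+\|w\|_{L^\infty L^2}^2\big)\lesssim\delta b_0^2\,2^l\theta^{-1-2\gamma},$$
which is negligible. The term in which a difference falls on $A$ is negligible by Lemma 6.2, exactly as in Step 1.

Only $\langle Zw,(\partial_\alpha A^\alpha)|\nabla|w\rangle$ remains. We have
$$2\partial_\alpha A^\alpha=\Box\big(g^\flat[\psi^\flat]\big)+g^\flat[\Box\psi^\flat]-(\Box g^\flat)[\psi^\flat].$$
In each term, the function $f$ on which $\Box$ acts has spectrum in $|\tau|\lesssim1$, $|\xi|\lesssim2^l$. By Proposition 5.2 and (5.2), it satisfies $\|\partial f_j\|_{S_j}\lesssim b_j$. Absorb the undifferentiated factor, if there is one, into $Zw$ by Proposition 5.1(a). Lemma 6.1(iv) then gives the bound
$$\theta^{-2\gamma}b_0^2\sum_{j\le l+O(1)}b_j2^{j(n/2-1)+j/6}\lesssim\delta b_0^2\,\theta^{-2\gamma}2^{l/6}.\qquad∎$$

## 8. Wrapping up

We now prove Proposition 3.3. We have $\partial_t\phi_0=\operatorname{Re}u$ and $|\nabla|\phi_0=-\operatorname{Im}u$. It therefore suffices to show that $\|u\|_{S_0}\lesssim c_0+\delta^{1/2}b_0$. The equation for $u$ is
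$$\mathcal Lu=-1_IP_0\mathcal N .$$

*Modulation.* Let $v$ have frequency $1$ and spectrum in $|\tau+|\xi||\sim2^d$, with $\|v\|_2=2^{-d/2}$. By Lemma 2.4(a) and Proposition 5.1(a), $\|1_Iv\|_{S_0^0}\lesssim1$.

Apply Proposition 6.3. For the terms $B_l$ with $d<l\le-50$, use Lemma 6.2 with $\nu=0$. For $B_{\le\min(d,-50)}$, use (6.1) and Cauchy–Schwarz. This gives
$$\Big|\int1_I\bar v\cdot P_0\mathcal N\Big|\lesssim\delta b_0\Big(1+\sum_{d<l\le-50}2^{\eta|l|}+2^{\eta d_-}\Big)\lesssim\delta b_0\,2^{\eta d_-}.$$
By duality and summation in $d$,
$$\|(1-Q^+_{\le d})u\|_2\lesssim\delta b_0\,2^{-d/2+\eta d_-}.$$
Hence $M_0^\eta(u)\lesssim\delta b_0$ and $\|u^-\|_2\lesssim\delta b_0$. By (2.3), the second bound controls the contribution of $u^-$ to every flux.

*Energy and flux.* Fix $\theta$, an interval $J\subset I$, and weights $W_\kappa\in\mathcal W(\kappa,1/\theta)$. Consider
$$\mathcal R=\operatorname{Re}\sum_{\kappa\in K_\theta}\int1_JW_\kappa\,\overline{P_\kappa u}\cdot P_\kappa P_0\mathcal N=\operatorname{Re}\int\bar v\cdot P_0\mathcal N,\qquad v=1_J\sum_\kappa P_\kappa(W_\kappa P_\kappa u).$$
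By (7.2), Lemma 7.1 and Proposition 5.1(a), $\|v\|_{S_0}\lesssim\theta^{-\gamma-2\eta}b_0$.

Choose $l$ so that $2^l=2^{-50}\theta^{6(n+1)}$. Estimate $\mathcal E$ by Proposition 6.3, and the terms $B_{l'}$ with $l'>l$ by Lemma 6.2. For $B_{\le l}$, apply Proposition 7.2 to each of the $O(\theta^{1-n})$ caps. We obtain
$$|\mathcal R|\lesssim\delta b_0^2\Big(\theta^{-\gamma-2\eta}\,2^{2\eta|l|}+\theta^{-n-1}2^{l/6}\Big)\lesssim\delta b_0^2\,\theta^{-2\gamma},\tag{8.1}$$
because $2\eta+12(n+1)\eta\le\gamma$.

First take $\theta=1$, $W=1$ and $J=[0,t]$. Since $u$ is free outside $I$, the energy identity and (8.1) give
$$\|u\|_{L^\infty L^2}^2\lesssim c_0^2+\delta b_0^2.$$
Next take general $\theta$ and $J=I$. Integrate Lemma 2.2 for $P_\kappa u$ over all time, and sum in $\kappa$. This gives
$$\frac12\sum_\kappa\int(L_\kappa W_\kappa)|P_\kappa u|^2\le\sum_\kappa\|P_\kappa u(T)\|_{L^2_x}^2+2|\mathcal R|\lesssim c_0^2+\delta b_0^2\,\theta^{-2\gamma}.$$
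The weights $W_\kappa$ can be chosen independently of each other. Hence $\theta^\gamma\mathcal F_{\theta,1/\theta}(u)\lesssim c_0+\delta^{1/2}b_0$.

This proves Proposition 3.3, and with it Proposition 3.2 and Theorem 1.1. ∎

## 9. Blow-up from small data when $p>2$

We prove Theorem 1.2. By the Besov embeddings we may assume $2<p<\infty$. A co-rotational map $\phi=(\frac xr\sin\vartheta,\cos\vartheta)$, where $r=|x|$, is a wave map when
$$\vartheta_{tt}-\vartheta_{rr}-\frac{n-1}r\vartheta_r+\frac{n-1}{2r^2}\sin2\vartheta=0 .$$

There is such a map $\phi^*$ that is smooth for $-2\le t<0$, has $\vartheta^*(t,0)=0$, and has gradient unbounded near $(0,0)$. For $n\ge3$, take $\vartheta^*=2\arctan\big(r/(\sqrt{n-2}\,|t|)\big)$; see [Sh, TS, BB]. For $n=2$, rescale and translate a smooth co-rotational blow-up solution from [RR, Theorem 1.1]. We will continue $\phi^*$ into the past so that it becomes a small solution plus a thin incoming shell.

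Let $0<r_0<1/10$ be small. Let $\phi^1$ be the solution with data $\chi(r/3r_0)\,\vartheta^*[-1]$ at time $-1$. After dilation by $r_0$, these data have fixed compact support and are $O(r_0)$ in every $C^M$. By Theorem 1.1, $\phi^1$ is global and smooth, and
$$\sup_t\|\partial\phi^1(t)\|_{\dot B^{n/p-1}_{p,1}}\lesssim\sup_t\|\partial\phi^1(t)\|_{\dot B^{n/2-1}_{2,1}}\lesssim r_0 .\tag{9.1}$$
By uniqueness it is co-rotational, with angle $\vartheta^1$. Moreover $\vartheta^1=\vartheta^*$ on the diamond $|t+1|+r\le3r_0$.

Put $y=t-r$ and $z=t+r$, and consider the half-strip
$$\Sigma=\{y\le-1-r_0,\ -1+r_0\le z\le1\}.$$
On $\Sigma$ we have $r\ge r_0$ and $t<0$. In terms of $w=r^{(n-1)/2}\vartheta$, the equation becomes
$$w_{yz}=r^{-2}H(r,w),\qquad H=-\frac{(n-1)(n-3)}{16}\,w-\frac{n-1}8\,r^{(n-1)/2}\sin\big(2r^{-(n-1)/2}w\big).$$
The function $H$ is uniformly Lipschitz in $w$ and vanishes at $w=0$. All its derivatives are bounded for $r\ge r_0$ and bounded $w$.

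On $\Sigma$, the integral $\int r^{-2}dy$ is bounded and $z$ ranges over a bounded interval. Picard iteration and Gronwall's inequality therefore solve the Goursat problem on $\Sigma$, with data on the side $y=-1-r_0$ and on either one of the two sides $z=\text{const}$. Differentiating the equation shows that the solution is bounded with all its derivatives whenever the data are.

By finite speed of propagation, $\vartheta^1$ has compact support on the side $z=1$. So $r^{(n-1)/2}\vartheta^1$ is bounded on $\Sigma$ with all its derivatives.

Now define $\vartheta$ on $\{t<0,\ z\le1\}$ as follows:

- $\vartheta=\vartheta^1$ where $z\le-1+r_0$;
- $\vartheta=\vartheta^*$ where $y\ge-1-r_0$;
- on $\Sigma$, $\vartheta$ solves the Goursat problem with these boundary values.

The first two definitions agree on their overlap. By uniqueness and the agreement on the diamond, the Goursat solution equals $\vartheta^1$ for $z\le-1+3r_0$, and it equals $\vartheta^*$ for $y\ge-1-3r_0$. So the resulting wave map is smooth. Also $r^{(n-1)/2}\vartheta$ is bounded on $\Sigma$ with all its derivatives.

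For large $T$, take the Cauchy data of $\vartheta$ at time $-T$. Multiply them by a smooth cutoff equal to $1$ for $r\le T+1/2$ and to $0$ for $r\ge T+1$. Let $\phi[-T]$ be the resulting classical data, and put $f=\partial\phi(-T)-\partial\phi^1(-T)$. Then $f$ is supported in the shell $|r-T|\le1$, and all its derivatives are $O_{r_0}(T^{-(n-1)/2})$. Hence, for every $M$,
$$\|f\|_{W^{M,p}}\lesssim_{r_0,M}T^{-(n-1)(1/2-1/p)}.$$
A ball of radius $R\ge1$ meets the shell in volume $O(R^{n-1})$. So Hölder's inequality gives $\|P_kf\|_{L^p}\lesssim2^{k(1-1/p)}\|f\|_{L^p}$ for $k\le0$. It follows that
$$\|f\|_{\dot B^{n/p-1}_{p,1}}\lesssim\|f\|_{W^{M,p}}\Big(1+\sum_{k\le0}2^{k(n-1)/p}\Big)\longrightarrow0\qquad(T\to\infty),$$
for a fixed $M>n$. By (9.1), the data are arbitrarily small if we choose first $r_0$ small and then $T$ large.

As long as the solution remains smooth, finite speed of propagation makes it agree with $\vartheta$ on $\{-T\le t<0,\ z\le1/2\}$. There it coincides with $\phi^*$ near $(0,0)$. It therefore blows up no later than time $0$. ∎

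## References

[ACP] G. Alberti, M. Csörnyei, D. Preiss, *Structure of null sets in the plane and applications*, European Congress of Mathematics, EMS, 2005.

[BB] P. Bizoń, P. Biernat, *Generic self-similar blowup for equivariant wave maps and Yang–Mills fields in higher dimensions*, Comm. Math. Phys. 338 (2015).

[CH] T. Candy, S. Herr, *On the division problem for the wave maps equation*, arXiv:1807.02066.

[CK] E. Chiodaroli, J. Krieger, *A class of large global solutions for the wave-map equation*, arXiv:1504.05051.

[G] P. Germain, *Besov spaces and self-similar solutions for the wave-map equation*, Comm. PDE 33 (2008).

[H] F. Hélein, *Régularité des applications faiblement harmoniques entre une surface et une variété riemannienne*, C. R. Acad. Sci. Paris 312 (1991).

[IT] M. Ifrim, D. Tataru, *Global solutions for 1D cubic defocusing dispersive equations: Part I*, Forum Math. Pi 11 (2023).

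[KM] S. Klainerman, M. Machedon, *Smoothing estimates for null forms and applications*, Duke Math. J. 81 (1995).

[KR] S. Klainerman, I. Rodnianski, *On the global regularity of wave maps in the critical Sobolev norm*, IMRN (2001).

[KRT] S. Klainerman, I. Rodnianski, T. Tao, *A physical space approach to wave equation bilinear estimates*, J. Anal. Math. 87 (2002).

[KS1] S. Klainerman, S. Selberg, *Remark on the optimal regularity for equations of wave maps type*, Comm. PDE 22 (1997).

[KS2] S. Klainerman, S. Selberg, *Bilinear estimates and applications to nonlinear wave equations*, Commun. Contemp. Math. 4 (2002).

[Kr] J. Krieger, *Global regularity of wave maps from $\mathbf R^{2+1}$ to $H^2$. Small energy*, Comm. Math. Phys. 250 (2004).

[NSU] A. Nahmod, A. Stefanov, K. Uhlenbeck, *On the well-posedness of the wave map problem in high dimensions*, Comm. Anal. Geom. 11 (2003).

[PV] F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

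[RR] P. Raphaël, I. Rodnianski, *Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang–Mills problems*, Publ. Math. IHÉS 115 (2012).

[Sh] J. Shatah, *Weak solutions and development of singularities of the $SU(2)$ $\sigma$-model*, Comm. Pure Appl. Math. 41 (1988).

[SS] J. Shatah, M. Struwe, *The Cauchy problem for wave maps*, IMRN (2002).

[ST1] J. Sterbenz, D. Tataru, *Energy dispersed large data wave maps in $2+1$ dimensions*, Comm. Math. Phys. 298 (2010).

[ST2] J. Sterbenz, D. Tataru, *Regularity of wave-maps in dimension $2+1$*, Comm. Math. Phys. 298 (2010).

[T1] T. Tao, *Global regularity of wave maps I. Small critical Sobolev norm in high dimension*, IMRN (2001).

[T2] T. Tao, *Global regularity of wave maps II. Small energy in two dimensions*, Comm. Math. Phys. 224 (2001).

[TVV] T. Tao, A. Vargas, L. Vega, *A bilinear approach to the restriction and Kakeya conjectures*, J. Amer. Math. Soc. 11 (1998).

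[Ta1] D. Tataru, *Local and global results for wave maps I*, Comm. PDE 23 (1998).

[Ta2] D. Tataru, *On global existence and scattering for the wave maps equation*, Amer. J. Math. 123 (2001).

[Ta3] D. Tataru, *Rough solutions for the wave maps equation*, Amer. J. Math. 127 (2005).

[TS] N. Turok, D. Spergel, *Global texture and the microwave background*, Phys. Rev. Lett. 64 (1990).

[WZ] S. Wang, Y. Zhou, *Physical space approach to wave equation bilinear estimates revisit*, arXiv:2303.13081.
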